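\documentclass{llncs}

\usepackage{amsmath,amssymb,enumerate,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.00in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}

\title{Constant-Rate Coding at the Adversarial Noise Threshold\\ for Distributed Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract} \setlength\parindent{16pt}
We study how much communication is needed to protect a distributed protocol from an adversary who corrupts the channels of a network with $n$ parties and $m$ edges. The largest tolerable error rate is known to be $\Theta(\frac1n)$, but on general networks, constant-rate simulations were known only for error rates $\O(\frac1m)$.

Our main result closes this gap. Every synchronous protocol on every strongly connected network can be compiled into a computationally efficient simulation which has constant rate and tolerates an $\Omega(\frac1n)$ fraction of adversarial substitutions, insertions and deletions. The order of speaking may depend on the inputs, the parties share no randomness, and the adversary sees all inputs and messages. The best previous constant-rate scheme in this model, due to Gelles, Kalai and Ramnarayan, has the same $\O(m)$ blowup in rounds, requires a fixed order of speaking, and tolerates the error rate $\Omega(\frac{1}{m \log m})$. When silence is not allowed to carry information, we still reach the error rate $\Omega(\frac1n)$ for every fixed-order protocol, with constant overhead if symbols have $\log\log n$ bits and with overhead $\O(\log\log n)$ if they are single bits.

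We then turn to adversaries with a separate budget on each edge. Hoza and Schulman located the noise threshold of polynomial-query black-box compilers in that setting. We show that above this threshold, all simulations need exponentially many rounds.
\end{abstract}

\section{Introduction}

Two parties can protect any conversation against a constant fraction of adversarial errors while lengthening it by only a constant factor \cite{sch96}. The subject of this paper is the corresponding statement for a network of $n$ parties and $m$ channels. Here one cannot hope to tolerate more than an $\O(\frac1n)$ fraction of errors, since that is enough for the adversary to impersonate a party. The question is whether this error rate can be tolerated at constant rate, that is, with a constant-factor increase in communication.

Three works frame the question. Jain, Kalai and Lewko \cite{jkl15} gave a positive answer for networks in which one party is adjacent to all the others, under a restriction on the order of speaking. Hoza and Schulman \cite{hs16} treated general networks and \emph{fully utilized} protocols, in which every edge carries a bit in every round. They obtained constant rate at the error rate $\Omega(\frac1m)$. They reached the error rate $\Omega(\frac1n)$ by rerouting messages through a sparse subnetwork, which multiplies the communication by $\O(\log n)$ on undirected graphs and by $\O(n)$ on strongly connected digraphs. (Making a general protocol fully utilized can cost a further factor of $m$.) Gelles, Kalai and Ramnarayan \cite{gkr19} allowed parties to remain silent, and accordingly allowed the adversary to insert and delete bits. For all protocols with a fixed order of speaking, they obtained constant rate at the error rate $\Omega(\frac{1}{m\log m})$, or $\Omega(\frac1m)$ if the adversary must choose her errors in advance.

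We work in the model of \cite{gkr19}, against an adversary who knows the inputs and sees every message. Our primary objective is to achieve constant rate and the optimal error rate together, with no assumption on the protocol and no assumption on the network beyond connectivity.

\subsection{Outline of our results}

The constant-rate schemes for general networks stop at $\frac1m$ for a common reason: each pair of neighbors checks its conversation over its own edge. A larger budget lets the adversary take over one edge for the whole execution and lie consistently to both endpoints. Removing edges, as in \cite{hs16}, prevents this attack, but it forces messages onto long detours.

We leave every message on its original edge, and move only the \emph{verification} to a sparse subnetwork. In outline:
\begin{enumerate}[(a)]
\item We run the protocol in pieces of about $n$ bits. Nobody knows in advance who will speak, so a piece is ended by a randomized halting signal. This signal also limits the traffic when the parties disagree about their place in the protocol.
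\item After each piece, every party computes a constant-length linear hash of what it has sent and received, and the hashes are added along a spanning tree. A correctly delivered message appears twice in the sum and cancels. Thus $\O(n)$ bits test all $m$ edges at once.
\item A leader reads the sum, decides whether to advance or to back up, and broadcasts its decisions under a tree code.
\end{enumerate}
An attacked edge is simply used again, and each error wastes $\O(n)$ bits in an amortized sense. The result (Theorem~\ref{thm:main}) is an efficient constant-rate simulation, tolerating the error rate $\Omega(\frac1n)$, of any protocol on any strongly connected digraph. This error rate is optimal up to a constant factor (Proposition~\ref{prop:negative}). On dense networks it exceeds that of \cite{gkr19} by a factor of order $n \log n$. We optimize communication and not time: the number of rounds grows by a factor of $\O(m)$, as in \cite{gkr19}, which is more than the $\O(\frac{m\log n}{n})$ achieved on undirected graphs in \cite{hs16}.

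When parties may be silent, the time at which a bit is sent carries information, and the proof of Theorem~\ref{thm:main} makes use of this. So we also consider a stricter model, in which listening must be paid for and silence cannot be detected. In that model we obtain constant rate and error rate $\Omega(\frac1n)$ for every fixed-order protocol, provided that symbols have $\log\log n$ bits or the parties share a secret random string. With one-bit symbols and private coins, the overhead is $\O(\log\log n)$ (Theorem~\ref{thm:metered}).

Finally, \cite{jkl15} and \cite{hs16} investigated whether higher error rates become tolerable if the adversary must spread her errors over the network. Both gave negative answers for black-box simulations. We remove the black-box assumption from the result of \cite{hs16} (Theorem~\ref{thm:per-edge}). In particular, on a strongly connected network, tolerating the error rate $\frac4n$ on each edge requires exponentially many rounds.

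\subsection{Prior work}

Multiparty interactive coding began with Rajagopalan and Schulman \cite{rs94}, who treated stochastic noise. For a constant rate of stochastic noise, constant-rate coding is impossible in several multiparty models \cite{begh18,gk19,ekps25}. For adversarial noise, besides the three works above, Censor-Hillel, Gelles and Haeupler \cite{cgh19} tolerate the error rate $\Omega(\frac1n)$ with overhead $\O(n\log^2 n)$ on asynchronous networks of unknown topology, a setting we do not address. Aggarwal, Dani, Hayes and Saia \cite{adhs17} tolerate an unknown amount of noise with logarithmic overhead, assuming private channels. With pre-shared randomness, \cite{gkr19} tolerates the error rate $\Omega(\frac{1}{m\log\log m})$ at constant rate.

Several of our ingredients are borrowed. Fischer and Parter \cite{fp23} add linear sketches of sent and received messages along spanning trees, so that correct messages cancel. They use this, together with rewinding, to resist mobile edge faults in highly connected networks. Their sketches have polylogarithmic size and their objective is round complexity. A central party directs the simulation in \cite{jkl15}, and backing up under a tree code goes back to \cite{sch96,rs94}. Hashing in two stages, with a small-bias first stage that is analyzed by a union bound over error patterns, is due to Haeupler \cite{h14} (see also \cite{gkr19}). It was pointed out in \cite{gkr19} that parties who are out of step can waste $\Omega(n^2)$ bits at a time. The permission rule in our Appendix~\ref{apx:metered} is a relative of the flag passing introduced there. Explicit good tree codes were recently constructed by Dittmer and Ostrovsky \cite{do26} and by Wang \cite{w26}. We use Wang's code and decoder only to make the computations efficient.

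\subsection{Notation} \label{sec:notation}

The network is a simple digraph $G = (V,E)$ with $n \geq 2$ vertices and $m$ edges, known to all parties. An undirected graph is regarded as a symmetric digraph. Logarithms are to base $2$, $[k] = \{1,\dots,k\}$, and the constants hidden by $\O$ and $\Omega$ are absolute.

A protocol runs for a fixed number of synchronous rounds. In each round, each party chooses a symbol from $\{0,1,\bot\}$ for each of its out-edges, where $\bot$ denotes silence. The choice is given by the party's \emph{transmission function}, which depends on its input, its private coins, and the symbols it received in earlier rounds. We take this function to be defined on all histories, including those which cannot arise without noise. The \emph{cost} of an execution is the number of symbols other than $\bot$ that the parties send. A protocol has cost at most $L$ if all of its noiseless executions do.

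An \emph{error} is a pair (round, edge) at which the symbol delivered differs from the symbol chosen. This covers substitutions, insertions and deletions. The adversary is computationally unbounded and may attack any edge at any time. She knows the inputs and everything sent so far, including in the current round, but she cannot foresee coin tosses.

We regard the coins of the protocol $\pi$ being simulated as part of its input. A simulation of $\pi$ \emph{succeeds} if every party outputs the symbols it would have received in the noiseless execution of $\pi$. The simulation \emph{tolerates the error rate $\rho$ with cost $K$ and failure probability $\eta$} if, for every input and every adversary, the following holds with probability at least $1-\eta$: either the number of errors exceeds $\rho$ times the cost of the execution, or the simulation succeeds and its cost is at most $K$. Note that an adversary who provokes extra traffic thereby enlarges her own budget. A simulation of a $T$-round protocol is \emph{efficient} if each party runs in time polynomial in $n$ and $T$, given oracle access to its own transmission function.

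\section{Constant Rate Against Adversaries with a Global Budget}

\subsection{Optimal error tolerance at constant rate on strongly connected networks} \label{sec:main}

\begin{theorem} \label{thm:main}
There is a compiler $C$ with the following property. Let $\pi$ be a $T$-round protocol of cost at most $L$ on a strongly connected digraph, where $n \leq L \leq mT$. Then $C(\pi)$ tolerates an error rate of $\Omega(\frac1n)$ with cost $\O(L)$ and failure probability $2^{-10L/n}$. It is efficient, uses only private coins, and runs in $\O(mT)$ rounds.
\end{theorem}

Every $T$-round protocol has cost at most $mT$, so the upper bound on $L$ is no restriction.

\subsubsection{Coding tools}

We use three known constructions. The first is a tree code.

\begin{lemma}[{\cite[Theorem 1.1]{w26}}] \label{lem:tree}
There are constants $a \in \mathbb{N}$ and $\alpha \in (0,1)$, a map $\mathcal{T}$ from streams of bits to streams of $a$-bit characters whose $t$th character depends only on the first $t$ bits, and a decoder, with the following property. Suppose that for every $s \leq t$, at most $\alpha(t-s+1)$ of the characters $y_s,\dots,y_t$ differ from the corresponding characters of $\mathcal{T}(c)$. Then on input $y_1,\dots,y_t$, the decoder returns the first $t$ bits of $c$. Encoding and decoding take deterministic polynomial time.
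\end{lemma}

Without the last sentence, this follows from the tree codes of \cite{sch96} and minimum-distance decoding. We arrange that the decoder returns some $t$-bit string on every input of length $t$. For $X \subseteq [N]$, define
\[
X^* = \bigl\{t \in [N] : |X \cap [s,t]| > \alpha(t-s+1) \text{ for some } s \in [t]\bigr\}.
\]
If characters are corrupted only at times in $X$, then decoding is correct at every time outside $X^*$. The next fact is standard.

\begin{lemma} \label{lem:shadow}
$X \subseteq X^*$ and $|X^*| \leq |X|/\alpha$.
\end{lemma}
\begin{proof}
For the inclusion, take $s=t$. For the bound, take the largest $t \in X^*$ with a witnessing interval $[s,t]$, and repeat with the largest element of $X^*$ below $s$. This covers $X^*$ by disjoint intervals, in each of which $X$ has density more than $\alpha$. \qed
\end{proof}

\begin{lemma}[\cite{nn93,aghp92}] \label{lem:bias}
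For all $k \geq 1$ and $\delta \in (0,\frac12]$, a random string in $\F_2^k$ can be generated from a uniform seed of $\O(\log(k/\delta))$ bits, in time polynomial in $k$ and $\log(1/\delta)$, so that any $j$ linearly independent homogeneous linear equations hold simultaneously with probability at most $2^{-j}+\delta$.
\end{lemma}

(The cited generators have bias at most $\delta$. The form above follows by averaging over the $2^j$ linear combinations of the equations.)

\begin{lemma}[\cite{j72}] \label{lem:block}
There is a constant $\gamma>0$ such that for every $k$, there is a binary code with $k$-bit messages and length $\O(k)$ which corrects $\gamma k$ errors, with polynomial-time encoding and decoding.
\end{lemma}

\subsubsection{Slicing}

Let $d = \lceil m/n \rceil$. Each party $v$, of outdegree $d_v^+$, divides its out-edges into $d$ groups of size at most $\lceil d_v^+/d \rceil$. Replace each round of $\pi$ by $d$ rounds, which we call \emph{slices}. In the $j$th of these, each party transmits only on its $j$th group. The sliced protocol has $M = dT$ slices and the same cost as $\pi$, and we continue it with silent slices forever. Even if all parties are executing different slices, the number of bits they send at one time is at most
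\begin{equation} \label{eqn:slice}
\sum_{v} \lceil d_v^+/d \rceil \leq m/d + n \leq 2n.
\end{equation}
Let $C_0 \geq 200$ be an integer constant to be chosen later, and put
\[
N = C_0 \lceil L/n \rceil, \qquad W = \lceil nM/L \rceil, \qquad q = \lceil \log (nW) \rceil .
\]
The simulation will have $N$ iterations, each of which attempts at most $W$ slices. Since $n \leq L \leq nM$ and $m \geq n$, we have
\begin{equation} \label{eqn:sizes}
nN = \O(L), \qquad nNW = \O(nM) = \O(mT).
\end{equation}
Throughout, $F$ denotes the total number of errors in the execution.

\subsubsection{The backbone}

Choose a party to be the \emph{leader}, and fix a spanning out-branching and a spanning in-branching rooted at it. Their union $H$ is strongly connected and has fewer than $2n$ edges. We use four procedures on $H$. Each takes a fixed number of rounds, and its cost bound holds whatever the adversary does.

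\begin{itemize}
\item \emph{Broadcast.} The leader sends $\O(1)$ bits down the out-branching on a fixed schedule, and each party forwards what it received. Silence in place of an expected bit is read as $0$. This takes $\O(n)$ bits and $\O(n)$ rounds.
\item \emph{Aggregation.} Each party holds a one-bit flag and a vector in $\F_2^8$. Partial results are passed up the in-branching in the same manner. In the absence of errors, the leader learns the AND of the flags and the sum of the vectors. This takes $\O(n)$ bits and $\O(n)$ rounds.
\item \emph{Pulse.} To convey a number $i \in [2^q]$, the leader sends one bit to each of its children in the out-branching in round $i$. Every other party sends one bit to each of its children in the round after it first hears from its parent. In the absence of errors, each party deduces $i$ from the arrival time and its own depth. (If it hears nothing at a legal time, it assumes $i=1$.) This conveys $q$ bits at cost less than $n$, in $2^q+n = \O(nW)$ rounds.
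\item \emph{Announcement.} To convey a string of $\O(Nq)$ bits, the leader pads it and splits it into $q$ strings of a common length $k$, where $N \leq k = \O(N)$. It encodes each of them by Lemma~\ref{lem:block}, and sends the $j$th bits of the $q$ codewords in the $j$th of $\O(N)$ pulses. Each party receives at most $F$ wrong pulses, so if $F \leq \gamma N$, then everyone decodes correctly. This takes $\O(nN)$ bits and $\O(nNW)$ rounds.
\end{itemize}

\subsubsection{Description of the simulation}

The simulation consists of a preamble, $N$ iterations, and a closing phase. In iteration $t$, each party $v$ produces a \emph{record} $z_t^v \in \F_2^{2mW}$ of the slices it executed, and the leader produces a \emph{decision} $c_t \in \{0,1\}$. Put $c_0 = 0$. The decisions define \emph{stacks} $S_t \subseteq [t-1]$: we set $S_1 = \emptyset$, and
\[
S_{t+1} = \begin{cases}
S_t \cup \{t\} & \text{if } c_t = 1,\\
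S_t \text{ with its largest element (if any) removed} & \text{if } c_t = 0.
\end{cases}
\]
The stack lists the iterations whose records are currently believed. For a set $S$ of iterations, let $Z^v(S) \in \F_2^{2mWN}$ be the vector whose $s$th block is $z_s^v$ if $s \in S$ and zero otherwise.

\paragraph{Preamble.} Let $\lambda = \O(q)$ be the integer defined in Equation~\ref{eqn:lambda} below, and let $b = 100(\lambda+2)$. The leader generates matrices $A_1,\dots,A_N \in \F_2^{b \times 2mWN}$, all together as one string, by Lemma~\ref{lem:bias} with $\delta = 2^{-(\lambda+2)N}$. The seed has $\O(Nq)$ bits, and the leader announces it.

\paragraph{Iteration $t$, control phase.} The leader broadcasts the $t$th character of $\mathcal{T}(c_0 \cdots c_{t-1})$. Each party $v$ decodes the $t$ characters it now holds, and computes from the result its \emph{estimate} $S_t^v \subseteq [t-1]$ of $S_t$.

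\paragraph{Iteration $t$, work phase.} Each party $v$ concatenates its records from the iterations in $S_t^v$, in increasing order. It treats the result as its view of an initial run of slices, and resumes the sliced protocol from there. All parties begin the phase \emph{active}. There are $W$ \emph{steps}, each of $n$ rounds, which proceed as follows.
\begin{enumerate}[(1)]
\item In the first round, every active party executes its next slice. For each bit that it sends, it tosses a \emph{halting coin}, which comes up heads with probability $\frac1n$.
\item The other $n-1$ rounds are a \emph{flood}. A party that has just tossed a head at once sends a bit on each of its out-edges in $H$. Any other party, active or not, does the same in the round after it first hears a bit on $H$ during this flood, if the flood is not yet over. A party that tossed a head or heard such a bit is inactive for the rest of the phase.
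\end{enumerate}
The record $z_t^v$ has two coordinates for each pair $(e,i) \in E \times [W]$. If $v$ is an endpoint of $e$ and was active at the start of step $i$, these hold the symbol that $v$ sent or received on $e$ in the first round of that step, with $0,1,\bot$ written as the three nonzero elements of $\F_2^2$. Otherwise they are zero.

\paragraph{Iteration $t$, check phase.} The leader generates a fresh matrix $B_t \in \F_2^{8 \times b}$ by Lemma~\ref{lem:bias} with $\delta = 2^{-8}$. It sends the seed, which has $\O(\log b)$ bits, in $\O(1)$ pulses. Each party $v$ sets its flag to $1$ exactly if
\[
S_s^v = S_t^v \cap [s-1] \quad \text{for every } s \in S_t^v,
\]
and computes $B_t A_t Z^v(S_t^v \cup \{t\})$ from its own copies of the matrices. The flags and vectors are aggregated. The leader sets $c_t = 1$ if it obtains the flag $1$ and the zero vector, and $c_t = 0$ otherwise.

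\paragraph{Closing phase.} The leader announces $c_1,\dots,c_N$. Each party concatenates its records from the iterations in $S_{N+1}$, and reads its output from the first $M$ slices.

\subsubsection{Progress}

\begin{definition} \label{def:sound}
A set $S$ of iterations is \emph{sound} if for every $s \in S$,
\begin{enumerate}[(i)]
\item $S_s^v = S \cap [s-1]$ for every party $v$, and
\item $\sum_v z_s^v = 0$.
\end{enumerate}
\end{definition}

Initial segments of a sound set are sound. Estimates and records are never revised, so whether a set is sound does not change with time.

\begin{lemma} \label{lem:sound}
\begin{enumerate}[(a)]
\item If the work phase of iteration $t$ has no errors, then $\sum_v z_t^v = 0$.
\item If $S$ is sound, then there is a number $p$ such that each party's concatenated records from $S$ form its view of the first $p$ slices of the noiseless execution.
\end{enumerate}
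\end{lemma}
\begin{proof}
Only the endpoints of $e$ contribute to the coordinates $(e,i)$ of $\sum_v z_t^v$. These coordinates vanish exactly if both endpoints were inactive at step $i$, or both were active and the symbol on $e$ was delivered correctly. Since $G$ is connected, $\sum_v z_t^v=0$ exactly if all parties were active for the same number of steps, and no error occurred in the first round of any of those steps.

In an error-free step, either nobody tosses a head and nobody becomes inactive, or the flood reaches everyone, because distances in $H$ are at most $n-1$. This proves (a).

For (b), condition (ii) shows that the parties' concatenations line up step by step. We induct along these steps. By (i), in each step every party acted on precisely the part of its concatenation that precedes the step. That part is correct by induction, so the party sent the correct symbols, and by (ii) they were delivered. \qed
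\end{proof}

Define
\[
Z_t = \sum_v Z^v(S_t \cup \{t\}).
\]
Call iteration $t$ a \emph{collision} if $Z_t \neq 0$ but $B_tA_tZ_t = 0$, where the matrices are those generated by the leader. Let $X$ be the set of iterations in which at least one error occurs. Call an iteration \emph{quiet} if it is not a collision and does not belong to $X^*$.

\begin{lemma} \label{lem:progress}
Suppose every party decodes the preamble correctly, and at most $N/25$ iterations are not quiet. Then $S_{N+1}$ has a sound initial segment with at least $23N/25$ elements.
\end{lemma}
\begin{proof}
Let $g(S)$ be the size of the longest sound initial segment of $S$, and let $\Phi(S) = 2g(S) - |S|$. Then $\Phi(S_1) = 0$ and $\Phi(S) \leq g(S)$. Adding or removing a largest element changes $\Phi$ by exactly $1$ in absolute value, so no iteration decreases $\Phi$ by more than $1$. It therefore suffices to show that each quiet iteration $t$ increases $\Phi$ by $1$.

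Each party has received wrong tree code characters only in iterations belonging to $X$. Since $t \notin X^*$, Lemma~\ref{lem:tree} gives $S_t^v = S_t$ for all $v$ simultaneously. Moreover, iteration $t$ has no errors. So, by linearity, the leader obtains the vector $B_tA_tZ_t$, and it obtains the flag $1$ exactly if $S_t$ satisfies (i).

Suppose $S_t$ is sound. By Lemma~\ref{lem:sound}(a), so is $S_t \cup \{t\}$. Hence the flag is $1$ and $Z_t = 0$, so $c_t = 1$ and $\Phi$ increases.

Suppose $S_t$ is not sound. If (i) fails, the flag is $0$. If (ii) fails, then $Z_t \neq 0$, and $B_tA_tZ_t \neq 0$ because $t$ is not a collision. In both cases $c_t = 0$. The element removed lies outside the longest sound initial segment, so $\Phi$ again increases. \qed
\end{proof}

\subsubsection{Hashing}

In the next two lemmas, \emph{with high probability} means except with probability $\O(2^{-\kappa N})$, where $\kappa>0$ and the hidden constant do not depend on $C_0$. The input and the adversary are arbitrary.

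\begin{lemma} \label{lem:collisions}
With high probability, either $F > N$ or there are at most $3N/100$ collisions.
\end{lemma}
\begin{proof}
Call a collision $t$ \emph{early} if $A_tZ_t = 0$, and \emph{late} otherwise.

The vector $A_tZ_t$ is determined before $B_t$ is drawn. So, conditioned on everything that came before, iteration $t$ is a late collision with probability at most $2^{-8}+2^{-8} < \frac{1}{100}$. By Azuma's inequality, with high probability there are at most $N/50$ late collisions.

The adversary learns all the $A_t$ in the preamble, so for early collisions we use a union bound over what she might do. Fix in advance a tape of halting coins for each party. These tapes are independent of the $A_t$. A \emph{scenario} consists of a string of decisions $c_1 \cdots c_N$ and a list of at most $N$ errors in the control and work phases, each specified by its round, its edge, and the symbol delivered. The preamble and the check phases influence the control and work phases only through the decisions. Hence a scenario determines all estimates and records, and therefore $Z_1,\dots,Z_N$, without reference to any of the matrices.

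Let $U$ be the number of pairs (round, edge) in the control and work phases, so that $N \leq U = \O(NnWm)$. There are at most $2^N \sum_{j \leq N} \binom{U}{j} 3^j \leq (6eU/N)^N \leq 2^{\lambda N}$ scenarios, where
\begin{equation} \label{eqn:lambda}
\lambda = \lceil \log (6eU/N) \rceil = \O(q).
\end{equation}
Fix a scenario, and a set $J$ of at least $N/100$ iterations $t$ for which it gives $Z_t \neq 0$. The conditions $A_tZ_t = 0$ for $t \in J$ are $b|J| \geq (\lambda+2)N$ nontrivial linear equations in the entries of the matrices. They are linearly independent, since they involve different rows. By Lemma~\ref{lem:bias}, they all hold with probability at most $2 \cdot 2^{-(\lambda+2)N}$. Summing over the scenarios and the at most $2^N$ sets $J$, we find that except with probability $2^{1-N}$, every scenario has fewer than $N/100$ early collisions. If $F \leq N$, then the actual execution follows one of the scenarios. \qed
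\end{proof}

\subsubsection{Halting}

We now show that work phases rarely end too soon, and that they are not too expensive even when the parties are out of step. List the halting coins in the order in which they are tossed, breaking ties in a fixed way. Call an iteration \emph{short} if there is a head among the first $\lfloor n/100 \rfloor$ coins tossed in it.

\begin{lemma} \label{lem:halting}
There is a constant $C_1$ such that with high probability, at most $N/50$ iterations are short and the execution costs at most $C_1 n(N+F)$.
\end{lemma}
\begin{proof}
Conditioned on the past, an iteration is short with probability at most $\frac1{100}$. Azuma's inequality gives the first claim.

The list of coins is an initial segment of an infinite sequence of independent coins. Cut that sequence into blocks of $2n$. Each block contains a head with probability at least $1-e^{-2} > \frac45$. By the Chernoff bound and a union bound over $j$, with high probability the following holds for every $j \geq N$: at least half of the first $j$ blocks contain a head.

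Call a step \emph{eventful} if it contains an error or a head. At most $F$ steps contain an error. An error-free step with a head leaves every party inactive, so each iteration has at most one such step. (This is why inactive parties continue to relay floods.) Thus there are at most $N+F$ eventful steps.

By Equation~\ref{eqn:slice}, the coins of one step meet at most two blocks. So if the execution tosses $j$ complete blocks of coins, then either $j < N$ or $j/2 \leq 2(N+F)$. One coin is tossed for each bit sent in a slice, so there are $\O(n(N+F))$ such bits. Flood bits are sent only in eventful steps, fewer than $2n$ in each. The rest of the simulation always costs $\O(nN)$. \qed
\end{proof}

\begin{proof}[of Theorem~$\ref{thm:main}$]
Choose $C_0$ large enough that the conclusions of Lemmas~\ref{lem:collisions} and~\ref{lem:halting} both hold except with probability $2^{-10L/n}$, and assume that they hold. Let $\epsilon = \min\{\gamma, \alpha/100\}$ and $\rho = \epsilon/(2C_1n)$. Suppose $F$ is at most $\rho$ times the cost. Then $F \leq \frac{\epsilon}{2}(N+F)$, and so $F \leq \epsilon N$. In particular, the cost is $\O(nN) = \O(L)$.

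Since $F \leq \gamma N$, both announcements are decoded correctly. By Lemma~\ref{lem:shadow}, $|X^*| \leq F/\alpha \leq N/100$. There are at most $3N/100$ collisions, so at most $N/25$ iterations are not quiet. By Lemma~\ref{lem:progress}, $S_{N+1}$ has a sound initial segment $S$ with $|S| \geq 0.92N$. By Lemma~\ref{lem:sound}(b), the records from $S$ correctly describe the first $p$ slices for some $p$. The simulation succeeds if $p \geq M$.

Suppose instead that $p<M$. At most $N/100$ iterations contain an error and at most $N/50$ are short, so at least $0.89N \geq 178L/n$ iterations in $S$ are error-free and not short. Each of these either covers $W$ slices, or was ended by a head and therefore covers more than $n/100$ bits of the noiseless execution. There are fewer than $M/W \leq L/n$ of the first kind, and at most $100L/n$ of the second. This is a contradiction.

Each iteration takes $\O(nW)$ rounds, so by Equation~\ref{eqn:sizes} the simulation takes $\O(mT)$ rounds. All vectors and matrices have size polynomial in $n$ and $T$, and the algorithms of Lemmas~\ref{lem:tree}, \ref{lem:bias} and~\ref{lem:block} run in polynomial time, so the simulation is efficient. \qed
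\end{proof}

\subsubsection{Negative result}

The error rate in Theorem~\ref{thm:main} cannot be improved by more than a constant factor, at any cost. The attack is essentially the one in \cite{jkl15}. We give the details because in our model the adversary's budget depends on the execution.

\begin{proposition} \label{prop:negative}
Let $G$ be strongly connected, with $n \geq 80$. Let $\pi$ be a protocol on $G$ in which each party has one input bit and everyone learns the parity of the inputs. Then every private-coin simulation of $\pi$ has failure probability at least $\frac15$ at the error rate $160/n$.
\end{proposition}
\begin{proof}
Let $\eta$ be the failure probability, and let the true input $x'$ be uniformly random. The adversary picks a uniformly random party $v$, and lets $x$ be $x'$ with the bit of $v$ flipped. She connects the other parties to an imaginary copy of $v$ with input $x_v$, and she connects $v$ to imaginary copies of the other parties. This produces two noiseless executions of the simulation, on $x$ and on $x'$. They are exchangeable, and each of them is independent of $v$.

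Let $k$ and $k'$ be their costs, and let $k_v$ and $k_v'$ count only the bits on edges incident to $v$. The adversary makes at most $k_v+k_v'$ errors, and the real execution costs at least $k-k_v$. By symmetry, $k' \leq k$ with probability at least $\frac12$. By Markov's inequality, each of the bounds $k_v \leq 40k/n$ and $k_v' \leq 40k'/n$ fails with probability at most $\frac1{20}$. So with probability at least $\frac25 - \eta$, all three inequalities hold and the execution on $x$ succeeds. In that case there are at most $80k/n$ errors, the cost is at least $k/2$, and the parties other than $v$ give outputs that imply the wrong parity. Hence $\eta \geq \frac25 - \eta$. \qed
\end{proof}

\subsection{Simulations that learn nothing from silence} \label{sec:metered}

The pulses and floods above rely on the fact that waiting is free. In the following \emph{metered} model it is not. Symbols are strings of $\beta$ bits. In each round, a party chooses the edges on which it will send and the edges to which it will listen, and each choice adds one to the cost. It learns nothing from an edge to which it does not listen. If it listens to an edge on which nothing is sent, it hears a symbol of the adversary's choice, and she is not charged for this. An error is a symbol that is sent, listened to, and altered. A protocol has a \emph{fixed order} if the set of pairs (round, edge) that it uses does not depend on the input.

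\begin{theorem} \label{thm:metered}
Let $\pi$ be a fixed-order protocol which sends $L \geq n$ symbols of $\beta$ bits on a strongly connected digraph with $n \geq 4$. In the metered model with $\beta$-bit symbols, $\pi$ has a simulation which tolerates an error rate of $\Omega(\frac1n)$ with failure probability $2^{-10L/n}$, and whose cost and round complexity are
\begin{enumerate}[(a)]
\item $\O(L)$, using private coins if $\beta \geq \log\log n$, and using no coins if $\beta \geq \log n$;
\item $\O(L)$ for every $\beta$, using a shared random string hidden from the adversary;
\item $\O(L\log\log n)$ for $\beta = 1$, using private coins.
\end{enumerate}
\end{theorem}

We defer the proof to Appendix~\ref{apx:metered}. The parties again run in polynomial time. In (a) and (c) they use fixed public matrices, which depend only on $n$, $L$ and $\beta$, and a random choice of these is suitable with overwhelming probability.

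For a fully utilized $T$-round protocol, part (c) gives cost $\O(mT\log\log n)$. The simulations of \cite{hs16} send $\O(mT\log n)$ bits on undirected graphs and $\O(mnT)$ bits on strongly connected digraphs, although, unlike ours, they follow a schedule that is fixed in advance. We do not know whether the factor $\log\log n$ in (c) is necessary.

\section{Exponential Blowup Against Adversaries with a Per-Edge Budget}

In this section we adopt the model of \cite{hs16}. Every edge carries one bit in every round, and at \emph{per-edge error rate} $\rho$ the adversary may flip a $\rho$ fraction of the bits on each edge. The \emph{chain-length} $R$ of a digraph is the largest number of distinct vertices on a walk, so $R=n$ if the digraph is strongly connected.

Hoza and Schulman showed that the per-edge error rate $\Omega(\frac1R)$ can be tolerated in $\O(mT)$ rounds. They showed that higher rates, even a constant rate on the complete graph, can be tolerated in a number of rounds exponential in $T$. They also proved that the rate $\frac4R$ defeats every simulation that accesses its inputs only through polynomially many black-box queries. This left open the possibility of short simulations that examine their inputs freely. Taking $k = R-1$ below, so that $\frac2k \leq \frac4R$, rules it out.

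\begin{theorem} \label{thm:per-edge}
Let $G$ be a digraph with chain-length $R$, let $1 \leq k < R$, and let $T \geq k(nk+n+2)$. There is a $T$-round protocol on $G$ such that every simulation of it which has failure probability at most $\frac12$ at the per-edge error rate $\frac2k$ takes at least $2^{T/k-n-5}/(k^2m)$ rounds. This holds even with shared randomness.
\end{theorem}

As in \cite{jkl15,hs16}, the adversary silences the parties one after another. The analysis is a round elimination argument of the kind used for pointer chasing \cite{nw93,y20}. For two parties with separate budgets, an exponential lower bound was proved by Braverman and Efremenko \cite{be14}.

\begin{proof}
Choose distinct parties $v_1,\dots,v_{k+1}$ such that $v_{i+1}$ is reachable from $v_i$ for each $i$. Let $\ell = \lfloor T/k \rfloor - n \geq nk+2$. For $i \leq k$, party $v_i$ receives a function $f_i : \{0,1\}^\ell \to \{0,1\}^\ell$, and the other parties have no input. Define $p_0 = 0^\ell$ and $p_i = f_i(p_{i-1})$. In the protocol, each $v_i$ in turn streams $p_i$ along a simple path to $v_{i+1}$. This takes at most $k(\ell+n) \leq T$ rounds, and the output of $v_{k+1}$ contains $p_k$.

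Consider a $\tilde{T}$-round simulation on independent, uniformly random functions. Our adversary will not depend on the coins of the simulation, so it suffices to bound the success probability with those coins fixed. If $\tilde{T} < k$, then $v_{k+1}$ receives fewer than $nk$ bits, and even without noise it finds $p_k$ with probability at most $2^{nk-\ell} \leq \frac14$. So assume $\tilde{T} \geq k$. The adversary divides the rounds into $k$ consecutive segments, each of length at most $\lceil \tilde{T}/k \rceil \leq 2\tilde{T}/k$. During segment $i$, she replaces every bit leaving $v_i$ by $0$. Each edge is attacked in at most one segment, so she stays within her budget.

Let $\Pi_i$ be the list of all bits delivered in the first $i$ segments. Each delivered bit is a function of its sender's input and of earlier delivered bits. Hence the inputs remain independent conditioned on $\Pi_i$. Let $\Delta_i$ be the expected total variation distance between the conditional distribution of $p_i$ given $\Pi_i$ and the uniform distribution. We claim that
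\begin{equation} \label{eqn:drift}
\Delta_1 = 0, \qquad \Delta_i \leq \Delta_{i-1} + \sqrt{m\tilde{T}2^{-\ell}} \quad (2 \leq i \leq k).
\end{equation}

Fix $i$, and let $h(\Pi_{i-1},y) \in [0,1]$ be the distance from uniform of $f_i(y)$ given $\Pi_{i-1}$. Let $f_{-i}$ denote the inputs other than $f_i$. Since $v_i$ is silenced in segment $i$, both $\Pi_i$ and $p_{i-1}$ are functions of $(\Pi_{i-1},f_{-i})$, and given $\Pi_{i-1}$, the function $f_i$ is independent of $f_{-i}$. Conditioning on more information can only increase the expected distance from uniform, so
\[
\Delta_i \leq \E\, h(\Pi_{i-1},p_{i-1}).
\]
For $i=1$ the right-hand side is zero, because $\Pi_0$ is empty. For $i \geq 2$, replacing $p_{i-1}$ by an independent uniform string changes it by at most $\Delta_{i-1}$. By the inequalities of Pinsker and Jensen,
\[
2^{-\ell} \sum_y \E\, h(\Pi_{i-1},y) \leq \Bigl(2^{-\ell} \sum_y I(f_i(y);\Pi_{i-1})\Bigr)^{1/2}.
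\]
The values $f_i(y)$ are independent, so the last sum is at most $I(f_i;\Pi_{i-1}) \leq m\tilde{T}$. This proves Equation~\ref{eqn:drift}.

The output of $v_{k+1}$ is a function of $\Pi_k$, so it is correct with probability at most $2^{-\ell} + \Delta_k \leq \frac14 + k(m\tilde{T}2^{-\ell})^{1/2}$. For this to be at least $\frac12$, we need $\tilde{T} \geq 2^{\ell}/(16k^2m) \geq 2^{T/k-n-5}/(k^2m)$. \qed
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:metered}} \label{apx:metered}

\subsection{Description of the simulation}

We first treat part (a). From Section~\ref{sec:main} we keep the number $N$, the stacks, the broadcasts and the aggregations. Broadcasts and aggregations follow a fixed schedule, so they still cost $\O(n)$ each in the metered model. There are no slices, halting coins, floods or pulses, and there is no preamble. The remaining changes are as follows.

\paragraph{Permission.} Parties with different estimates may each believe that it is their turn to send $n$ symbols. The following rule replaces the halting coins as a limit on this waste. Let $y^u$ be the sequence of tree code characters that $u$ has received in control phases (or sent, if $u$ is the leader). The estimate $S_t^u$ is a function of the first $t$ characters of $y^u$. Regard $y^u$ as $a$ streams of bits, and encode each of them by $\mathcal{T}$.

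The leader is always \emph{permitted}. In the control phase of iteration $t$, when $u$ forwards a character to its child $w$ in the out-branching, it also sends the $t$th characters of these $a$ encodings, and a bit saying whether $u$ is permitted. The child decodes a guess for $y^u$, and computes from it a guess for $S_t^u$. The child is permitted in iteration $t$ if it received the bit $1$ and its guess equals $S_t^w$. This adds $\O(n)$ to the cost and the length of the phase.

\paragraph{Work.} List the transmissions of $\pi$ in order of time, breaking ties arbitrarily. Cut the list into \emph{chunks} of $n$ transmissions, the last possibly shorter, and continue with empty chunks. The work phase has $n$ rounds. A permitted party $v$ treats its records from $S_t^v$ as its view of the first $|S_t^v|$ chunks, and executes the next chunk. It sends or listens in round $i$ only if it is an endpoint of the $i$th transmission of that chunk. A party that is not permitted does nothing.

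The record $z_t^v \in (\F_2^\beta)^n$ has as its $i$th entry the symbol that $v$ sent or heard in round $i$, or zero if there was none. In condition (i) of Definition~\ref{def:sound}, and in the definition of the flag of $v$, we require in addition that $v$ was permitted in iteration $s$.

\paragraph{Check and closing.} Put $\lambda = \beta + \lceil \log(2en) \rceil$ and $b = 100(\lambda+2)$. The matrices $A_t \in \F_2^{b \times \beta nN}$ are fixed in advance, as explained below. The seed of $B_t$ has $\O(\log b)$ bits. This is $\O(1)$ symbols when $\beta \geq \log\log n$, so the seed is sent by an ordinary broadcast. When $\beta \geq \log n$ we have $b = \O(\beta)$, so we take $B_t$ to be the identity and aggregate all $b$ bits, using no coins. In the closing phase, the leader encodes $c_1 \cdots c_N$ by Lemma~\ref{lem:block} and broadcasts the codeword one bit at a time.

\subsection{Analysis of the simulation}

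\begin{lemma} \label{lem:permission}
Every party is permitted in every iteration outside $X^*$, and every execution costs $\O(n(N+F))$.
\end{lemma}
\begin{proof}
For an edge $e = (u,w)$ of the out-branching, let $X_e$ be the set of iterations with an error on $e$. If $t \notin X_e^*$, then in iteration $t$ the child $w$ receives the correct permission bit, and by Lemma~\ref{lem:tree} it computes $S_t^u$ correctly. In that case, $w$ is permitted exactly if $u$ is permitted and $S_t^w = S_t^u$.

If $t \notin X^*$, then all estimates equal $S_t$, and $t$ lies in no $X_e^*$ because $X_e \subseteq X$. So all parties are permitted, by induction on depth.

For an arbitrary $t$, walk from a permitted party toward the leader until reaching the leader or the head of an edge $e$ with $t \in X_e^*$. All parties on this walk are permitted and have the same estimate. Hence the permitted parties hold at most $1 + |\{e : t \in X_e^*\}|$ distinct estimates. Parties with the same estimate execute the same chunk, at a total cost of at most $2n$. By Lemma~\ref{lem:shadow}, the work phases together cost at most
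\[
2n\Bigl(N + \sum_e |X_e^*|\Bigr) \leq 2n(N + F/\alpha).
\]
Everything else costs $\O(nN)$. \qed
\end{proof}

\begin{proof}[of Theorem~$\ref{thm:metered}$]
(a) Suppose that in iteration $s$ all parties were permitted and had the same estimate. Then $\sum_v z_s^v$ is the list of differences between the symbols sent and the symbols heard, and we call this vector $\zeta_s$. For all other $s$, put $\zeta_s = 0$. Altogether, $\zeta_1,\dots,\zeta_N$ have at most $F$ nonzero entries in $\F_2^\beta$. Redefine $Z_t$ to have $s$th block $\zeta_s$ for $s \in S_t \cup \{t\}$ and zero elsewhere, and define collisions and quiet iterations in terms of this $Z_t$.

Lemma~\ref{lem:progress} remains true. Indeed, in a quiet iteration $t$, all parties are permitted and hold the estimate $S_t$, and $\sum_v z_t^v = 0$. If $S_t$ violates (i), then some flag is $0$ and $c_t=0$. If $S_t$ satisfies (i), then all flags are $1$ and the new $Z_t$ equals $\sum_v Z^v(S_t \cup \{t\})$, so the earlier proof applies. By the induction in Lemma~\ref{lem:sound}(b), the records from a sound set $S$ correctly describe the first $|S|$ chunks.

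The vectors $Z_t$ are determined by the decisions and by $\zeta_1,\dots,\zeta_N$. When $F \leq N$, the number of possibilities for these, over all networks, protocols and inputs, is at most
\[
2^N \sum_{j \leq N} \binom{nN}{j} 2^{\beta j} \leq (2en2^\beta)^N \leq 2^{\lambda N}.
\]
Choose the $A_t$ uniformly at random. By the union bound in Lemma~\ref{lem:collisions}, except with probability $2^{-N}$, every one of these possibilities has fewer than $N/100$ early collisions. Fix such matrices. Late collisions are bounded as before, and there are none if $B_t$ is the identity. We choose $C_0$ so that the bound on late collisions fails with probability at most $2^{-10L/n}$.

Now argue as in the proof of Theorem~\ref{thm:main}, with Lemma~\ref{lem:permission} in place of Lemma~\ref{lem:halting}. At a suitable error rate $\Omega(\frac1n)$ we have $F \leq \epsilon N$. So the cost is $\O(L)$, the closing phase is decoded correctly, and $S_{N+1}$ has a sound initial segment with at least $0.92N \geq \lceil L/n \rceil$ elements. This segment covers all of $\pi$. The number of rounds is $\O(nN) = \O(L)$.

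(b) Replace $B_tA_t$ by a uniformly random matrix with $8$ rows, read from an unused part of the shared string. No seed is sent. The vector $Z_t$ is independent of this matrix, so each iteration is a collision with conditional probability at most $2^{-8}$. By Azuma's inequality, with high probability there are at most $3N/100$ collisions. The rest of the proof of (a) does not depend on $\beta$.

(c) Pad each bit of $\pi$ to a symbol of $\beta' = \lceil \log\log n \rceil$ bits, and apply (a). Send each symbol of the resulting simulation as a codeword of $\O(\beta')$ bits from Lemma~\ref{lem:block}, with parties sending or listening for whole codewords. The cost and the number of rounds are multiplied by the length of the code. Altering a symbol requires more than $\gamma\beta'$ bit errors, so the rate of symbol errors is at most a constant times the rate of bit errors. \qed
\end{proof}

\end{document}
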